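\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbf{A}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\DD{\mathbb{D}}
\def\e{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Vanishing Magnetic Fields and Spectral Multipliers\\ in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The magnetic Laplacians of a surface are the Fourier modes of a sub-Laplacian in dimension three. We study sub-Laplacians on closed three-manifolds whose field vanishes to a finite order $\kappa$ along tori. We show that the number of derivatives needed in the Mihlin--H\"ormander theorem depends on the dynamics of the singular curves that foliate these tori. If the foliation is linear, the threshold is exactly $3/2$, for every $\kappa$ and every metric. If it has a hyperbolic closed leaf and $\kappa$ is odd, the threshold is at least $1+(\kappa+4)/6$ for every metric. In particular, in dimension three the threshold is unbounded, and it exceeds half the dimension on an open set of structures.

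\medskip
\noindent{\it Keywords.} Magnetic Laplacian; Sub-Laplacian; Spectral Multiplier; Singular Curve.

\medskip
\noindent{\it MR (2020) Subject Classification}: 42B15, 35H20, 53C17, 81Q20.
\end{abstract}

\section{Introduction}

Let $H(\beta\A)=(D+\beta\A)^2$, $D=-i\nabla$, be a magnetic Laplacian whose field vanishes to maximal order $\kappa_*<\infty$. Extending results of Montgomery \cite{Mo} and Helffer and Mohamed \cite{HM}, Shen \cite{Sh} proved that its Dirichlet and Neumann ground state energies in a bounded Lipschitz domain are comparable to $\beta^{2/(\kappa_*+2)}$ for large $\beta$. In the plane, the operators $H(\beta\A)$ are the Fourier modes in $t$ of
\begin{equation}\label{lift}
-(\partial_1+A_1\partial_t)^2-(\partial_2+A_2\partial_t)^2 .
\end{equation}
The zero curves of the field lift to the singular (abnormal) curves of the corresponding sub-Riemannian structure. Montgomery's motivation was to find out how these curves affect the analysis of \eqref{lift}. The growth rate of the ground state energy detects only the order of vanishing. Here we turn from the bottom of the spectrum to the $L^p$ functional calculus, and show that it detects the global dynamics of the singular curves.

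Let $M$ be a closed, connected, oriented three-manifold with a smooth volume form $d\mu$. Let $\alpha$ be a nowhere vanishing one-form, and give $\cD=\ker\alpha$ a smooth metric. We write $\nabla$ for the gradient along $\cD$ and $\cL=\nabla^*\nabla$ for the sub-Laplacian. The role of the magnetic field is played by the function $B$ in $\alpha\wedge d\alpha=B\,d\mu$. We always assume the following.

\begin{itemize}
\item[(H)] The set $\Sigma=\{B=0\}$ is a finite, possibly empty, disjoint union of embedded tori transverse to $\cD$. Near each of them $B$ is a nonvanishing multiple of $x^\kappa$, where $x$ is a defining function and the order $\kappa\ge1$ may depend on the torus.
\end{itemize}
The line field $\cD\cap T\Sigma$ defines the \emph{characteristic foliation} of $\Sigma$, whose leaves are the singular curves. Let $\kappa_*$ be the largest order, with $\kappa_*=0$ if $\Sigma=\emptyset$, and put $Q=\kappa_*+4$.

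Fix a nonzero $\chi\in C_0^\infty(0,\infty)$ and let
$$
\|F\|_{(s)}=|F(0)|+\sup_{\lambda>0}\|\chi F(\lambda\,\cdot)\|_{C^s}.
$$
The \emph{threshold} $\varsigma(\cL)$ is the infimum of those $s>0$ for which
\begin{equation}\label{MH}
\|F(\sqrt{\cL})\|_{L^p\to L^p}\le C_{p,s}\|F\|_{(s)}\qquad\text{for all $F$ and all }1<p<\infty .
\end{equation}
It is known that
\begin{equation}\label{known}
3/2\le\varsigma(\cL)\le Q/2 .
\end{equation}
The lower bound, half the topological dimension, is due to Martini, M\"uller and Nicolussi Golo \cite{MMN}. The upper bound, half the doubling dimension, is the version in \cite{DOS} of the theorem of Christ \cite{Ch} and Mauceri and Meda \cite{MaMe}.

We call the foliation of a torus \emph{linear} if some diffeomorphism onto a quotient $\R^2/\Lambda$ takes its leaves to parallel lines.

\begin{thm}\label{main-1}
Suppose that the characteristic foliation is linear on each component of $\Sigma$. Then, for every metric and every volume form,
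$$
\varsigma(\cL)=3/2 .
$$
Moreover, $F(\sqrt\cL)$ is of weak type $(1,1)$ if $\|F\|_{(s)}<\infty$ for some $s>3/2$.
\end{thm}

\begin{remark}
The theorem applies to the direct sum over $\beta\in\Z$ of the magnetic Laplacians on a closed oriented surface, if the field vanishes to constant finite order along each of finitely many disjoint closed curves (Section \ref{sec-ex}). The threshold equals half the dimension on Heisenberg groups by the work of M\"uller and Stein \cite{MS} and Hebisch \cite{He}. The same is known, for instance, on $SU(2)$ \cite{CS}, for Grushin operators in the plane \cite{DaM}, and on the Engel group \cite{HY}. Those proofs use representation theory or separation of variables. In Theorem \ref{main-1} the metric need not have any symmetry, and the step $\kappa_*+2$ is arbitrary.
\end{remark}

A closed leaf is \emph{hyperbolic} if the derivative of its return map is different from $1$.

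\begin{thm}\label{main-2}
Suppose that a component of $\Sigma$ of odd order $\kappa$ contains a hyperbolic closed leaf. Then, for every metric and every volume form,
$$
\varsigma(\cL)\ge1+\frac{\kappa+4}{6}\ge\frac{11}{6}.
$$
\end{thm}

\begin{cor}\label{main-3}
The threshold is unbounded among sub-Laplacians with real-analytic coefficients on the three-torus. Also, consider the $C^\infty$-open set of forms $\alpha$ on $M$ that satisfy {\rm(H)} with $\kappa_*=1$. For $\alpha$ in an open dense subset of it, $\varsigma(\cL)\ge11/6$ for every metric and every volume form.
\end{cor}

Both alternatives occur in one elementary family. On $(\R/2\pi\Z)^3$ let
\begin{equation}\label{family}
\cL_h=X^*X+Y^*Y,\qquad X=\partial_x,\quad Y=\partial_y+(\cos x+h\sin t)\partial_t .
\end{equation}
We shall see that
\begin{equation}\label{jump}
\varsigma(\cL_h)=\tfrac32\quad\text{if }|h|<1,\qquad\qquad \tfrac94\le\varsigma(\cL_h)\le\tfrac52\quad\text{if }|h|>1,
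\end{equation}
although the field $B=\pm\sin x$ does not depend on $h$.

\begin{remark}
Whether the threshold of a sub-Laplacian always equals half the dimension was a long-standing question; see \cite{MM,MMN}. The recent preprint \cite{Two} gives larger thresholds on certain two-step groups. Such groups must have dimension at least eight, by \cite{MM}. The examples here are stable under perturbation when $\kappa=1$, and three is the least dimension in which a proper distribution can be bracket generating.

We do not determine the exact threshold in Theorem \ref{main-2}. Nor do we treat hyperbolic leaves of even order, or foliations that are neither linear nor have a hyperbolic leaf.
\end{remark}

We now describe the proofs. At energy $\lambda^2$ the relevant field strengths are $\beta\lesssim\lambda^{\kappa+2}$, in agreement with Shen's theorem. For Theorem \ref{main-1} we split a kernel according to the size of $\beta$. The distribution $\cD$ has many infinitesimal symmetries even if the metric has none. Commuting two of them with a multiplier that oscillates at scale $1/R$, we confine the piece of strength $\beta$ to a layer of thickness $R/\beta$. This replaces the weighted Plancherel estimates of \cite{He,MS}. Linearity of the foliation is used for propagation over long distances.

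For Theorem \ref{main-2} we observe that along a hyperbolic leaf $\cL$ is modeled on a magnetic Laplacian with field comparable to $\beta e^{-hy}x^\kappa$. A wave that starts near the bottom of the spectrum follows the zero line into an ever weaker field. Within a distance $C\log\lambda$ it gains a power of $\lambda$ in volume. Propagation along singular curves was studied by Savale \cite{Sa} and by Colin de Verdi\`ere and Letrouit \cite{CL}. Our quasimodes are of Born--Oppenheimer type, as in \cite{DR}.

Throughout, $d$ is the Carnot--Carath\'eodory distance and $\mathcal B(p,r)$ is a ball for it. Sections of $\cD$ are called horizontal, and $P$ denotes a product of $|P|$ fixed smooth horizontal vector fields. Fourier transforms are normalized by $G(\xi)=\int\widehat G(\tau)e^{i\tau\xi}d\tau$.

\section{Local models and a commutator estimate}

We use three standard facts about sub-Laplacians of bracket generating distributions on closed connected manifolds.

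First, $\cos(\tau\sqrt\cL)$ enlarges supports by at most $|\tau|$ in the distance $d$ \cite{Me}. This also holds on covering spaces. By hypoellipticity the operator preserves $C_0^\infty$.

Second, $\mu$ is doubling \cite{NSW} and the heat kernel satisfies Gaussian upper bounds \cite{JS}. Hence, for a Schwartz function $\phi$ and $j\ge0$,
\begin{equation}\label{heat}
\|\cL^{j/2}\phi(\sqrt\cL/\lambda)\delta_p\|_2\le C\lambda^j\mu(\mathcal B(p,1/\lambda))^{-1/2}.
\end{equation}

Third, the estimates of Rothschild and Stein \cite{RS}, together with the spectral gap above the constants, give
\begin{equation}\label{RS}
\|Pu\|_2\le C\|\cL^{|P|/2}u\|_2 .
\end{equation}

In this section and the next, the hypothesis of Theorem \ref{main-1} is in force.

\begin{lemma}\label{lem-chart}
Each point of $M$ lies in a chart in which $\cD=\ker(dt-x^{\kappa+1}dy)$, of one of two kinds:
\begin{enumerate}
\item[\rm(i)] a cube $(-4,4)^3$ centered at the point, with $\kappa=0$;
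\item[\rm(ii)] a collar $(-4,4)_x\times(\R^2_{y,t}/\Lambda)$ of the component of $\Sigma$ containing the point.
\end{enumerate}
\end{lemma}

\begin{proof}
Off $\Sigma$ this is Darboux's theorem, followed by a dilation. On a component of $\Sigma$ choose linear coordinates in which the leaves are $t=\text{const}$. Extend them along the flow of a horizontal field $\partial_x$ transverse to $\Sigma$. Then $\cD=\ker(dt-b\,dy)$ with $b=0$ at $x=0$, and $B$ is a nonvanishing multiple of $\partial_xb$. Thus $b=x^{\kappa+1}q$ with $q\ne0$. Replace $x$ by $x|q|^{1/(\kappa+1)}$, change the sign of $y$ if necessary, and dilate.
\end{proof}

Let $U_r$ denote $(-r,r)^3$ in case (i) and $\{|x|<r\}$ in case (ii). Finitely many sets $U_{1/2}$ cover $M$, so we fix one chart. In case (i) put $\Lambda=(8\Z)^2$. Choose a smooth $8$-periodic function $a$, equal to $x^{\kappa+1}$ on $[-3,3]$, such that $a'$ has only zeros of finite order. Consider
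$$
M'=(\R/8\Z)\times(\R^2/\Lambda)\qquad\text{and its cover}\qquad\widetilde M=(\R/8\Z)\times\R^2,
$$
with the form $\alpha'=dt-a(x)dy$. Its kernel is spanned by $X=\partial_x$ and $Y=\partial_y+a(x)\partial_t$, and is bracket generating. Extend the metric and the volume from $U_3$ to $M'$, and lift them to $\widetilde M$. The resulting operators are $\cL'$ and $\widetilde\cL$.

A vector field $W$ is a \emph{symmetry} if $[W,X]$ and $[W,Y]$ are horizontal. For a function $\psi$ put
$$
W_\psi=\psi\,\partial_t+\frac{Y\psi}{a'}X-\frac{X\psi}{a'}Y .
$$
Then $\alpha'(W_\psi)=\psi$, and by Cartan's formula the Lie derivative of $\alpha'$ along $W_\psi$ is $(\partial_t\psi)\alpha'$. So $W_\psi$ is a symmetry whenever it is smooth. We need two such fields.

Let $\zeta\in C_0^\infty(U_2)$ equal $1$ on $U_1$, and depend only on $x$ in case (ii). Then $Z=W_\zeta$ is a symmetry of $M'$, supported in $U_2$, with $Z=\partial_t$ on $U_1$. We lift $\zeta$ and $Z$ to $\widetilde M$.

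Next let $\vartheta$ be smooth and nondecreasing, with $\vartheta(t)=t$ for $|t|\le1$ and $\vartheta'$ compactly supported. Put $\vartheta_1(y)=c\,\vartheta(y/c)$, where $c>0$ is so small that $|a\vartheta_1|\le1/2$. Define on $\widetilde M$
\begin{equation}\label{Theta}
\Theta=\vartheta(t)-a(x)\vartheta_1(y),\qquad E=W_{\zeta_1\Theta},
\end{equation}
where $\zeta_1(x)\in C_0^\infty(-3,3)$ equals $1$ on $[-2,2]$. For $|x|\le2$,
$$
E=\Theta\,\partial_t+\vartheta_1(y)Y+\frac{\vartheta'(t)-\vartheta_1'(y)}{\kappa+1}\,xX .
$$
Hence $E$ is smooth, and it vanishes at the points $(x,0,0)$ with $|x|\le2$. The coefficients of $Z$ and $E$ are bounded together with all their derivatives.

The next lemma is a form of Peller's Bernstein inequality for functions of operators \cite{Pe}.

\begin{lemma}\label{lem-comm}
Let $W$ be $Z$ or $E$. Let $G$ be an even Schwartz function with $\operatorname{supp}\widehat G\subset[-T,T]$. Then, for $g\in C_0^\infty(\widetilde M)$,
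$$
\big\|[W,G(\widetilde\cL^{1/2})]g\big\|_2\le CT\|G\|_\infty\big(\|\nabla g\|_2+\|g\|_2\big).
$$
\end{lemma}

\begin{proof}
On pairs $(u,V)$, with $u$ a function and $V$ a horizontal field, consider the self-adjoint operator $\DD(u,V)=(\nabla^*V,\nabla u)$. Let $W$ act by $W(u,V)=(Wu,[W,V])$. If $X_1,X_2$ is an orthonormal horizontal frame, then
\begin{align*}
[W,\nabla u]-\nabla(Wu)&=\sum_j\big([W,X_j]u\big)X_j+\sum_j(X_ju)[W,X_j],\\
W\nabla^*V-\nabla^*[W,V]&=-V(\operatorname{div}W).
\end{align*}
Since $W$ is a symmetry, it follows that $\|[W,\DD]v\|_2\le C(\|\DD v\|_2+\|v\|_2)$.

Take $v=(g,0)$. Then $G(\DD)v=(G(\widetilde\cL^{1/2})g,0)$, and $e^{i\tau\DD}v$ is smooth and compactly supported. The function $\Psi(\tau)=[W,\DD]e^{i\tau\DD}v$ satisfies $\|\Psi(\tau)\|_2\le C(\|\nabla g\|_2+\|g\|_2)$. By Duhamel's formula, for any $v'$ in $L^2$,
$$
\langle[W,G(\DD)]v,v'\rangle=i\Big(\iint_{[0,T]^2}-\iint_{[-T,0]^2}\Big)\widehat G(\tau+\tau')\,\langle\Psi(\tau),e^{-i\tau'\DD}v'\rangle\,d\tau\,d\tau'.
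$$
Convolution with $\widehat G$ has norm $\|G\|_\infty$ on Hilbert space valued $L^2(\R)$. Each integral is therefore at most $T\|G\|_\infty\sup_\tau\|\Psi(\tau)\|_2\,\|v'\|_2$.
\end{proof}

\section{Upper bounds}

Fix an even Schwartz function $\phi$, positive on $[-2,2]$, with $\operatorname{supp}\widehat\phi\subset[-1,1]$.

\begin{thm}\label{thm-dyadic}
Let $0<\e<1$ and $R\ge1$, and let $G$ be an even Schwartz function with $\operatorname{supp}\widehat G\subset[-R,R]$. Then, for $\lambda\ge\lambda_0$,
$$
\|(G\phi)(\sqrt\cL/\lambda)\|_{L^1\to L^1}\le C\big(R^{\frac32+\e}\|G\|_\infty+R^{-2}\|\widehat G\|_1\big),
$$
where $C$ and $\lambda_0$ do not depend on $G$ or $R$.
\end{thm}

Put $T=R/\lambda$. Write $\mathcal G$, $\mathcal G'$, $\widetilde{\mathcal G}$ for the function $G(\sqrt{\cdot}/\lambda)$ of $\cL$, $\cL'$, $\widetilde\cL$. We have to estimate $\|\mathcal Gk\|_1$, where $k=\phi(\sqrt\cL/\lambda)\delta_p$ and $p\in U_{1/2}$. We translate $(y,t)$ so that $p=(x_0,0,0)$, and define $\Theta$ and $E$ in the new coordinates. All constants remain uniform in $p$. Fix an integer $N$ with $\e(N-\frac12)\ge7$. A small constant $r_0>0$ is chosen first, and then $\lambda_0$ is taken large.

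Let
$$
\omega(r)=r^2(|x_0|+r)^\kappa,\qquad\Pi(r,r')=\{|x-x_0|\le r,\ |y|\le r,\ |t-a(x_0)y|\le r'\}.
$$
Along a horizontal curve, $d(t-a(x_0)y)=(a(x)-a(x_0))\,dy$. So for small $r$ the $r$-neighborhood of $\Pi(Cr,r')$ lies in $\Pi(C'r,r'+C'\omega(r))$. Also, $\mu(\mathcal B(p,r))\approx r^2\omega(r)$ by \cite{NSW}. Set
$$
\beta_1=1/\omega(1/\lambda)\le\lambda^{\kappa+2}.
$$
We say that a smooth function $f$ has \emph{strength} $\beta$ if
$$
\operatorname{supp}f\subset\Pi(C/\lambda,C/\beta)\qquad\text{and}\qquad\|Pf\|_2\le C_P\lambda^{|P|+1}\beta^{1/2}\quad\text{for all }P,\ |P|\ge0 .
$$
By \eqref{heat} and \eqref{RS}, $k$ has strength $\beta_1$. An \emph{atom} of strength $\beta$ is a function $f$ of strength $\beta$ that can be written, for each $1\le n\le N$, as $f=\beta^{-n}Z^ng_n$ with $g_n$ of strength $\beta$.

\begin{lemma}\label{lem-atoms}
Let $\beta_0=2^{-J}\beta_1$, $J\ge0$, exceed a large constant. Then $k$ is the sum of a function $f_0$ of strength $\beta_0$ and of $J+1$ atoms with strengths in $[\beta_0,\beta_1]$.
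\end{lemma}

\begin{proof}
For bounded $\psi$ supported in $[-1,1]$, let $\psi_\beta(t)=\beta\psi(\beta t)$. Convolution in $t$ commutes with $X$ and $Y$. If $u$ is supported in an interval of length $C/\beta_1$, then
$$
\|u*\psi_\beta\|_{L^2(\R)}\le\|u\|_{L^1(\R)}\|\psi_\beta\|_{L^2(\R)}\le C(\beta/\beta_1)^{1/2}\|u\|_{L^2(\R)}.
$$
Hence $k*\psi_\beta$ has strength $\beta$ for $\beta_0\le\beta\le\beta_1$. It is supported in $U_1$, where $Z=\partial_t$.

Choose $\varphi\in C_0^\infty(-\frac12,\frac12)$ with integral $1$ and vanishing moments of orders $1,\dots,N-1$. Then
$$
k=k*\varphi_{\beta_0}+\sum_{j=1}^Jk*(\varphi-\varphi_{1/2})_{2^j\beta_0}+(k-k*\varphi_{\beta_1}).
$$
The first $N$ primitives of $\varphi-\varphi_{1/2}$ and of $\delta_0-\varphi$ are bounded and supported in $[-1,1]$. So every term except the first is an atom.
\end{proof}

\begin{lemma}\label{lem-cover}
Let $f$ be an atom of strength $\beta$, regarded as a function on $\widetilde M$ supported near $p$. Assume that $\beta\ge1/T$ if $T\le r_0$, and that $\beta\ge R$ if $T>r_0$. Then
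$$
\|\widetilde{\mathcal G}f\|_1\le CR^{3/2}\|G\|_\infty .
$$
\end{lemma}

\begin{proof}
Let $\|G\|_\infty=1$, $u=\widetilde{\mathcal G}f$ and $g=g_1$. Both $u$ and $\widetilde{\mathcal G}g$ are supported within Euclidean distance $CT$ of $p$. The field $V=\Theta Z-\zeta E$ is horizontal, because $\alpha'(V)=\Theta\zeta-\zeta\zeta_1\Theta=0$. From $\beta f=Zg$ we obtain
\begin{equation}\label{key}
\beta\Theta u=\zeta\,\widetilde{\mathcal G}Eg+\zeta\,[E,\widetilde{\mathcal G}]g+V\widetilde{\mathcal G}g-\Theta\,[Z,\widetilde{\mathcal G}]g .
\end{equation}
On the support of $g$ we have $E=(t-a(x)y)\partial_t+yY$, with $|t-a(x)y|\le C/\beta$ and $|y|\le C/\lambda$. Since $\partial_tg=\beta f$, this gives $\|Eg\|_2\le C\lambda\beta^{1/2}$. The field $V$ is Lipschitz and vanishes at $p$, so
$$
\|V\widetilde{\mathcal G}g\|_2\le CT\|\nabla\widetilde{\mathcal G}g\|_2\le CT\|\nabla g\|_2\le CR\lambda\beta^{1/2}.
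$$
By Lemma \ref{lem-comm}, the two commutators in \eqref{key} obey the same bound. Therefore
\begin{equation}\label{weighted}
\|(1+\beta|\Theta|/R)\,u\|_2\le C\lambda\beta^{1/2}.
\end{equation}

We claim that
\begin{equation}\label{volume}
\int_{\operatorname{supp}u}(1+\beta|\Theta|/R)^{-2}d\mu\le CT^2R/\beta .
\end{equation}
Where $|t|\le1$, we have $\Theta=t-a(x)\vartheta_1(y)$, and it suffices to integrate first in $t$. The part of the support where $|t|>1$ is empty unless $T>r_0$. It has volume at most $CT^2$, since $x$ is bounded, and $|\Theta|\ge1/2$ on it. Its contribution is thus at most $CT^2(R/\beta)^2\le CT^2R/\beta$.

By \eqref{weighted}, \eqref{volume} and the Cauchy inequality, $\|u\|_1\le C\lambda TR^{1/2}=CR^{3/2}$.
\end{proof}

If $T\le r_0$, finite propagation speed gives $\mathcal Gf=\widetilde{\mathcal G}f$. For larger $T$ we use the fact that a strong field keeps the wave inside the chart.

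\begin{lemma}\label{lem-confine}
Let $T>r_0$, and let $f$ be an atom of strength $\beta\ge R^{1+\e}$. Then
$$
\|\mathcal Gf\|_{L^1(M)}\le\|\widetilde{\mathcal G}f\|_{L^1(\widetilde M)}+CR^{-3}\|\widehat G\|_1 .
$$
\end{lemma}

\begin{proof}
We work on $M'$ for $|\tau|\le T$. Let $\mathcal C=\cos(\tau\sqrt{\cL'})$ and $v_j=(\operatorname{ad}_Z^j\mathcal C)g_N$, where $\operatorname{ad}_Z=[Z,\cdot\,]$. For $j\ge1$ the function $v_j$ has zero Cauchy data, and
$$
(\partial_\tau^2+\cL')v_j=-\sum_{i=1}^j\binom ji(\operatorname{ad}_Z^i\cL')v_{j-i}.
$$
Because $Z$ is a symmetry, $\operatorname{ad}_Z^i\cL'$ is a combination, with smooth coefficients, of products $P$ with $1\le|P|\le2$.

Let $|v|_n$ be the sum of $\lambda^{-|P|}\|Pv\|_2$ over all words $P$ in $X,Y$ with $1\le|P|\le n$. By \eqref{RS},
$$
|v|_n\le C\lambda^{-1}\|\nabla(1+\lambda^{-2}\cL')^nv\|_2 .
$$
The energy inequality for the wave equation now gives $|v_0|_n\le C\lambda\beta^{1/2}$ and
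$$
\sup_\tau|v_j|_n\le CT\lambda\sum_{i<j}\sup_\tau|v_i|_{2n+2}.
$$
By induction, $|v_j|_n\le CR^j\lambda\beta^{1/2}$. The energy inequality bounds $\lambda^{-1}\|\partial_\tau v_j\|_2$ in the same way, so $\|v_N\|_2\le CR^{N+1}\lambda\beta^{1/2}$.

Now consider
$$
u=\mathcal Cf=\beta^{-N}\sum_{j=0}^N(-1)^j\binom NjZ^{N-j}v_j .
$$
Outside $U_2$ only the term $j=N$ survives. Let $\zeta_2\in C_0^\infty(U_3)$ satisfy $0\le\zeta_2\le1$ and $\zeta_2=1$ near $\overline U_2$. Then
$$
\|[\cL,\zeta_2]u\|_2\le CR\lambda^2\beta^{1/2}(R/\beta)^N .
$$
Duhamel's formula on $M$ and the choice of $N$ yield
$$
\|\cos(\tau\sqrt\cL)f-\zeta_2u\|_2\le CT^2R\lambda^2\beta^{1/2}(R/\beta)^N=CR^{7/2}(R/\beta)^{N-\frac12}\le CR^{-3}.
$$
Integrating against $\widehat G$, we get $\|\mathcal Gf\|_1\le\|\mathcal G'f\|_1+CR^{-3}\|\widehat G\|_1$. Finally, $\mathcal G'f$ is the periodization of $\widetilde{\mathcal G}f$, by uniqueness for the wave equation. Periodization does not increase the $L^1$ norm.
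\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dyadic}]
Suppose that $T\le r_0$. Apply Lemma \ref{lem-atoms} with $1\le\beta_0\omega(T)<2$. Then $2^J\le R^{\kappa+2}$. The function $\mathcal Gf_0$ is supported in $\Pi(CT,C\omega(T))$, so
$$
\|\mathcal Gf_0\|_1\le CT\omega(T)^{1/2}\lambda\beta_0^{1/2}\|G\|_\infty\le CR\|G\|_\infty .
$$
There are $O(\log 2R)$ atoms, and Lemma \ref{lem-cover} applies to each.

Suppose that $T>r_0$, so that $\lambda\le CR$. A function of strength at most $2R^{1+\e}$ then has $L^2$ norm at most $CR^{\frac32+\e}$. Since $\mu(M)<\infty$, this settles the case $\beta_1\le R^{1+\e}$. Otherwise apply Lemma \ref{lem-atoms} with $R^{1+\e}\le\beta_0<2R^{1+\e}$. The same remark takes care of $f_0$. There are again $O(\log 2R)$ atoms, and Lemmas \ref{lem-cover} and \ref{lem-confine} apply to each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
Let $s>\frac32+2\e$. Suppose first that $F$ is supported in $[\frac12,2]$, and extend it evenly. A Littlewood--Paley decomposition gives $F/\phi=\sum_{j\ge0}G_j$ with
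$$
\operatorname{supp}\widehat G_j\subset[-2^j,2^j],\qquad\|G_j\|_\infty\le C2^{-js}\|F\|_{C^s},\qquad\|\widehat G_j\|_1\le C2^j\|F\|_\infty .
$$
The kernel of $(G_j\phi)(\sqrt\cL/\lambda)$ vanishes where $\lambda d>2^j+1$. By Theorem \ref{thm-dyadic}, the kernel $K$ of $F(\sqrt\cL/\lambda)$ therefore satisfies
\begin{equation}\label{L1}
\sup_p\int_M|K(p',p)|\,(1+\lambda d(p',p))^\e\,d\mu(p')\le C\|F\|_{C^s},\qquad\lambda\ge\lambda_0 .
\end{equation}

For general $F$, the frequencies below $4\lambda_0$ involve only finitely many smooth eigenfunctions and may be discarded. Decompose the rest dyadically. By \eqref{L1}, the kernel $K_r$ of $F(\sqrt\cL)(1-e^{-r^2\cL})$ satisfies, for all $p$ and $r>0$,
$$
\int_{d(p',p)\ge r}|K_r(p',p)|\,d\mu(p')\le C\|F\|_{(s)}\sum_{\lambda\in2^\Z}\frac{\min(1,\lambda^2r^2)}{(1+\lambda r)^\e}\le C\|F\|_{(s)} .
$$
In the presence of doubling and Gaussian bounds, this condition and $L^2$ boundedness imply weak type $(1,1)$, by the theorem of Duong and McIntosh \cite{DM}. Interpolation and duality give \eqref{MH}. Thus $\varsigma(\cL)\le3/2$, and equality follows from \eqref{known}.
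\end{proof}

\section{Quasimodes along a hyperbolic leaf}

We now assume the hypothesis of Theorem \ref{main-2}. The auxiliary notation of Sections 2 and 3 is no longer used.

\begin{lemma}\label{lem-hyp}
Near the hyperbolic leaf there are coordinates $(x,y,z)$, with $y\in\R/\ell\Z$ and the leaf given by $x=z=0$, in which $\cD$ has the orthonormal frame
\begin{equation}\label{frame}
\partial_x,\qquad mY_0,\qquad\text{where}\quad Y_0=\partial_y+(hz+x^{\kappa+1}q)\partial_z .
\end{equation}
Here $h>0$ is a constant, $m$ and $q$ are smooth and positive, and $m=1$ for $x=0$.
\end{lemma}

\begin{proof}
Consider the unit speed flow along the leaves, directed so that the given leaf is repelling. Let $\ell$ be its length. By Sternberg's theorem \cite{St}, the return map is $z\mapsto e^{h\ell}z$ in a smooth coordinate on a transversal. Let $\ell+\varrho(z)$ be the return time, so that $\varrho(0)=0$. Move each point $z$ of the transversal along the flow for the time $-\sum_{n\ge1}\varrho(e^{-nh\ell}z)$. This series converges in $C^\infty$, and the new transversal has constant return time $\ell$. Hence the flow is generated by $\partial_y+hz\partial_z$ in suitable coordinates on $\Sigma$.

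Since $\cD$ is transverse to $\Sigma$, the problem $|\nabla x|=1$, $x|_\Sigma=0$, has a smooth local solution. Extend $y$ and $z$ to be constant along $\nabla x$. Then $\nabla x=\partial_x$, and the orthogonal unit horizontal field annihilates $x$. It therefore has the form $m(\partial_y+(hz+b)\partial_z)$, with $m=1$ and $b=0$ on $\Sigma$. As in Lemma \ref{lem-chart}, $b=x^{\kappa+1}q$ with $q\ne0$. Changing the sign of $z$ if necessary makes $q$ positive.
\end{proof}

Multiplying the metric by a constant does not change the threshold, so we assume that $\ell>2$. Lift to $y\in\R$ and put $t=e^{-hy}z$. In the coordinates $(x,y,t)$,
$$
Y_0=\partial_y+q\,\Xi,\qquad\Xi=e^{-hy}x^{\kappa+1}\partial_t,\qquad d\mu=Je^{hy}\,dx\,dy\,dt,
$$
where $J$ is a positive smooth function of $(x,y,z)$, periodic in $y$. The substitution
\begin{equation}\label{subst}
u=(Je^{hy})^{-1/2}v
\end{equation}
is unitary from Lebesgue measure to $d\mu$. It turns $\cL$ into
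\begin{equation}\label{conj}
\widehat\cL=-\partial_x^2-Y_0m^2Y_0-x^{\kappa+1}(\partial_zq)m^2Y_0+(\text{a bounded function}).
\end{equation}
Let $m_0(x,y)$ and $q_0(x,y)$ be the values of $m$ and $q$ at $z=0$. Extend them to all $x\in\R$ as functions that are bounded with all derivatives. Put
$$
Y_1=\partial_y+q_0\Xi,\qquad\cL_0=-\partial_x^2-Y_1m_0^2Y_1 .
$$
On functions $e^{i\beta t}\psi(x,y)$, the operator $\cL_0$ acts as the magnetic operator
$$
H_\beta=D_x^2+(D_y+\beta A)m_0^2(D_y+\beta A),\qquad A=e^{-hy}x^{\kappa+1}q_0 .
$$

We next fix the scales. Let $\theta=2/3$ in general, and $\theta=1/2$ if $m\equiv1$. Let $0<\sigma<1/10$, let $\lambda$ be large, and set
$$
\delta=\lambda^{-\sigma},\qquad w_0=(\lambda\delta)^{-1},\qquad w_1=\lambda^{-\theta}\delta,\qquad\beta_0=\lambda^{-1}w_0^{-\kappa-3}.
$$
The width of the wave at the position $y$ will be
$$
w(y)=(\lambda\beta_0e^{-hy})^{-\frac1{\kappa+3}}=w_0e^{h'y},\qquad h'=\frac h{\kappa+3}.
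$$
Define $T$ by $w(T)=w_1$. Then $T\approx\log\lambda$ and $e^{hT}=(w_1/w_0)^{\kappa+3}$. For $\xi\in[-1,1]^2$ let
$$
\eta=\lambda(1+\delta\xi_1),\qquad\beta=\beta_0(1+\delta\xi_2).
$$
An \emph{amplitude} is a smooth function $b(\xi,\rho,y)$ on $[-1,1]^2\times\R\times[-2,T+2]$ all of whose derivatives are $O((1+|\rho|)^{-n})$ for every $n$, uniformly in $\lambda$.

\begin{lemma}\label{lem-wkb}
There are a real function $S(y,\xi)$ with $S(0,\xi)=0$, and amplitudes $b_0,b_1$, such that
$$
(H_\beta-\eta^2)\big[e^{i(\eta y-S)}w^{-1/2}b_0(\xi,x/w,y)\big]=e^{i(\eta y-S)}w^{-1/2}b_1(\xi,x/w,y).
$$
As $\lambda\to\infty$, $b_0=\Psi_0(\rho,y)+o(1)$ uniformly, where $\Psi_0>0$ is independent of $\lambda$. Moreover,
\begin{equation}\label{S}
|\partial_y^j\partial_\xi^nS|\le C_{j,n}\lambda\delta^{2+|n|},\qquad\text{and}\qquad-\partial_{\xi_2}^2S\ge c\lambda\delta^4\quad\text{for }y\ge1 .
\end{equation}
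\end{lemma}

\begin{proof}
Let $\tilde w=(\eta\beta e^{-hy})^{-1/(\kappa+3)}$ and
$$
\epsilon=(\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3)=\big(\eta\tilde w^2,\ (\eta\tilde w)^{-2},\ \eta^2\tilde w^3,\ \tilde w\big).
$$
If $m\equiv1$, the parameter $\epsilon_2$ is omitted. By the choice of scales, $|\epsilon|\le C\delta$ for $-2\le y\le T+2$. Each $\partial_y\epsilon_j$ is a constant multiple of $\epsilon_j$. Each derivative in $\xi$ of a power of $\epsilon_j$ gains a factor $\delta$.

We look for a solution of the form
$$
\exp\Big(i\eta y-i\int_0^y\frac{\nu}{\epsilon_0}\,dy'\Big)\,\tilde w^{-1/2}\,\Psi(\rho,y),\qquad\rho=x/\tilde w .
$$
On $\Psi$, the operator $D_y+\beta A$ acts as $\eta(1+\epsilon_1\cM)$, where
$$
\cM=q_0(\epsilon_3\rho,y)\rho^{\kappa+1}-\nu-i\epsilon_0\big(\partial_y-h'(\rho\partial_\rho+\tfrac12)\big).
$$
Write $m_0^2=1+x\,m_1(x,y)$. Then $\tilde w^2(H_\beta-\eta^2)$ acts as
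\begin{equation}\label{scaled}
D_\rho^2+\epsilon_2\rho\,m_1+\cM m_0^2+m_0^2\cM+\cM m_0^2\epsilon_1\cM ,
\end{equation}
with $m_0$ and $m_1$ evaluated at $(\epsilon_3\rho,y)$. At $\epsilon=0$ this is $\mathfrak h_y-2\nu$, where
$$
\mathfrak h_y=D_\rho^2+2q_0(0,y)\rho^{\kappa+1}.
$$
Since $\kappa$ is odd and $q_0(0,y)>0$, the operator $\mathfrak h_y$ has a simple lowest eigenvalue $2\nu_0(y)>0$. Let $\Psi_0$ be its positive normalized eigenfunction. It is a Schwartz function, and the inverse of $\mathfrak h_y-2\nu_0$ on $\Psi_0^\perp$ preserves the Schwartz space. By scaling, all these objects are smooth and periodic in $y$.

Expand the coefficients of \eqref{scaled} in powers of $\epsilon_3$, and substitute formal series $\Psi=\sum\epsilon^n\Psi_n(\rho,y)$ and $\nu=\sum\epsilon^n\nu_n(y)$. The derivative $\partial_y$ preserves the degree in $\epsilon$ and always comes with a factor $\epsilon_0$. So the equation for a multi-index $n\ne0$ reads
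$$
(\mathfrak h_y-2\nu_0)\Psi_n-2\nu_n\Psi_0=\text{a Schwartz function determined by terms of degree}<|n| .
$$
It has a unique solution with $\Psi_n\perp\Psi_0$, and this solution is smooth and periodic in $y$. Truncate both series at a degree $K\ge2/\sigma$. By Taylor's formula, \eqref{scaled} applied to $\Psi$ is then $\delta^K$ times an amplitude. Note that $\tilde w^{-2}\delta^K\le C$.

The coefficients $\nu_n$ of monomials that do not contain $\epsilon_0$ are real. The coefficient of $\epsilon_0$ itself is
$$
-i\int_\R\Psi_0\big(\partial_y-h'(\rho\partial_\rho+\tfrac12)\big)\Psi_0\,d\rho=0 .
$$
Hence $\int_0^y\operatorname{Im}\nu/\epsilon_0$ is $O(T\delta)=o(1)$, together with all its derivatives. We absorb its exponential into $b_0$. We also absorb the ratio $\tilde w/w=1+O(\delta)$, which depends only on $\xi$.

Finally let $S=\int_0^y\operatorname{Re}\nu/\epsilon_0$. We have $\nu=\nu_0(y)+O(\delta)$ and
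$$
\frac1{\epsilon_0}=\lambda\delta^2e^{-2h'y}(1+\delta\xi_1)^{\frac2{\kappa+3}-1}(1+\delta\xi_2)^{\frac2{\kappa+3}}.
$$
This gives the first estimate in \eqref{S}. The second follows because $\nu_0\ge c>0$ and $0<\frac2{\kappa+3}<1$, while the remaining terms of $\nu$ contribute $O(\lambda\delta^5)$ to $\partial^2_{\xi_2}S$.
\end{proof}

\section{Lower bounds}

We superpose the quasimodes to get an approximate solution of the Schr\"odinger equation for times $0\le\tau\le\tau_1=T/(2\lambda)$. Fix a nonzero $\psi\ge0$ in $C_0^\infty((-1,1)^2)$. For an amplitude $b$, let
$$
I[b]=w^{-1/2}\int e^{i\Phi}\,b(\xi,x/w,y)\,\psi(\xi)\,d\xi,\qquad\Phi=\eta y+\beta t-\tau\eta^2-S(y,\xi).
$$
We consider $I[b]$ only in the slab $|y-2\lambda\tau|\le1$. Put $\cN=(\lambda\beta_0\delta^2)^{-1/2}$.

\begin{lemma}\label{lem-osc}
Let $b$ be an amplitude and let $r>0$ be fixed.
\begin{enumerate}
\item[\rm(a)] The $L^2(dx\,dy\,dt)$ norm of $I[b]$ in the slab is at most $C\cN$.
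\item[\rm(b)] $I[b]$ and its derivatives are $O(\lambda^{-\infty})$ where $|x|\ge r/2$, or $|y-2\lambda\tau|\ge1/2$, or $|t|\ge\lambda/(2\beta_0)$.
\item[\rm(c)] Let $\tau=0$ and $\Delta=|x|/w_0+\lambda\delta|y|+\beta_0\delta|t|$. Then $|I[b]|\le Cw_0^{-1/2}(1+\Delta)^{-4}$. Also, $|I[b_0]|\ge cw_0^{-1/2}$ where $\Delta\le c$.
\item[\rm(d)] Let $\tau=\tau_1$. Then $|I[b]|\le Cw_1^{-1/2}(\lambda\delta^4)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Substitute $x=w\rho$ and use Plancherel's theorem in $t$, which gives a factor $C(\beta_0\delta)^{-1}$ in the squared norm. For fixed $\xi_2$ and $\rho$, insert a smooth cutoff in $y$ and expand the square of the integral in $\xi_1$. By \eqref{S}, the $y$-derivative of the difference of the phases is $\lambda\delta(\xi_1-\xi_1')(1+O(\delta^2))$, and the higher derivatives are $O(\lambda\delta|\xi_1-\xi_1'|)$. Two integrations by parts in $y$ give the bound $C(1+\lambda\delta|\xi_1-\xi_1'|)^{-2}(1+|\rho|)^{-2}$. Its integral is $O((\lambda\delta)^{-1})$.

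(b) In the first case use the rapid decay in $\rho$. In the other two, integrate by parts in $\xi_1$ or $\xi_2$, using
$$
\partial_{\xi_1}\Phi=\lambda\delta\big(y-2\lambda\tau+O(T\delta)\big),\qquad\partial_{\xi_2}\Phi=\beta_0\delta t+O(\lambda\delta^3).
$$
All higher derivatives of $\Phi$ in $\xi$ are $O(\lambda\delta)$.

(c) Recall that $S(0,\xi)=0$. Up to a term independent of $\xi$, the phase is therefore $\lambda\delta y\,\xi_1+\beta_0\delta t\,\xi_2$ plus a function whose derivatives in $\xi$ are all $O(\lambda\delta^3|y|)$. Integration by parts gives the upper bound. For small $\Delta$ the phase is nearly constant in $\xi$, and the lower bound follows from $\Psi_0>0$.

(d) Let $n=\lambda\delta^4$. By \eqref{S},
$$
\partial_{\xi_1}^2\Phi=-\lambda\delta^2T+O(n),\qquad\partial_{\xi_1}\partial_{\xi_2}\Phi=O(n),\qquad\partial_{\xi_2}^2\Phi\approx n,
$$
and the derivatives of order three and higher are $O(\delta n)$. So the function $\xi\mapsto\Phi(\xi+\xi')-\Phi(\xi)$ has gradient at least $cn|\xi'|$ in length, and its higher derivatives are $O(n|\xi'|)$. Expand $|I[b]|^2$ and integrate by parts three times in $\xi$. This gives
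\[
|I[b]|^2\le Cw_1^{-1}\int_{\R^2}(1+n|\xi'|)^{-3}d\xi'\le Cw_1^{-1}n^{-2}.\qedhere
\]
\end{proof}

The next theorem contains Theorem \ref{main-2}.

\begin{thm}\label{thm-low}
Under the hypothesis of Theorem \ref{main-2}, $\varsigma(\cL)\ge1+(\kappa+4)/6$. If the frame \eqref{frame} can be chosen with $m\equiv1$, then $\varsigma(\cL)\ge1+(\kappa+4)/4$.
\end{thm}

\begin{proof}
Let $\zeta\in C_0^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$, let $r>0$ be small, and set
$$
v(\tau)=\zeta(x/r)\,\zeta(y-2\lambda\tau)\,\zeta(\beta_0t/\lambda)\,I[b_0].
$$
On its support,
\begin{equation}\label{z}
|z|\le e^{hy}\lambda/\beta_0=\lambda^2w^{\kappa+3}\le C\delta^4 .
\end{equation}
Since $\ell>2$, formula \eqref{subst} therefore defines a smooth function $u(\tau)$ on $M$.

We first show that
\begin{equation}\label{residual}
\|(i\partial_\tau-\cL)u\|_2\le C\lambda\delta\,\cN .
\end{equation}
By Lemma \ref{lem-wkb}, $(i\partial_\tau-\cL_0)I[b_0]=-I[b_1]$, which is $O(\cN)$ in $L^2$. Terms in which a cutoff is differentiated are negligible by Lemma \ref{lem-osc}(b). It remains to consider $\widehat\cL-\cL_0$. We have $Y_0=Y_1+(q-q_0)\Xi$ and
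$$
q-q_0=O(|z|),\qquad Y_0(q-q_0)=O(|x|+|z|),\qquad m^2-m_0^2=O(|xz|).
$$
Also, $Y_0(m^2)$ and $Y_1(m_0^2)$ are $O(|x|)$. By \eqref{conj}, $\widehat\cL-\cL_0$ is thus a combination, with bounded coefficients, of
$$
xzY_1^2,\quad zY_1\Xi,\quad z\Xi Y_1,\quad z\Xi^2,\quad z\Xi,\quad xY_1,\quad x\Xi,\quad1 .
$$
The first of these is absent if $m\equiv1$. Up to a change of amplitude, the operators $x$, $Y_1$ and $\Xi$ multiply $I[b]$ by $w$, $\lambda$ and $(\lambda w^2)^{-1}\le\lambda$, respectively. By \eqref{z} and Lemma \ref{lem-osc}(a), the first term contributes at most
$$
C\lambda^4w_1^{\kappa+4}\cN\le C\lambda^{2/3}\delta^5\cN ,
$$
since $\theta=2/3$ when it is present. The others contribute at most
$$
C(\lambda^2w_1^{\kappa+1}+\lambda w_1+1)\cN\le C\lambda\delta\,\cN .
$$
This proves \eqref{residual}.

Let $\chi_1\in C_0^\infty(\frac12,2)$ equal $1$ near $1$, and put
$$
F(\varrho)=\chi_1(\varrho/\lambda)e^{-i\tau_1\varrho^2},\qquad\text{so that}\qquad\|F\|_{(s)}\le C(\lambda T)^s .
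$$
Since $|\eta^2-\lambda^2|\le C\lambda^2\delta$, the estimates above also give $\|(\cL-\lambda^2)u(0)\|_2\le C\lambda^2\delta\,\cN$. Hence $\|u(0)-\chi_1(\sqrt\cL/\lambda)u(0)\|_2\le C\delta\,\cN$. Together with \eqref{residual} and Duhamel's formula, this yields
\begin{equation}\label{approx}
\|F(\sqrt\cL)u(0)-u(\tau_1)\|_2\le CT\delta\,\cN=o(\cN).
\end{equation}

Define the initial and final volumes
$$
V_0=\cN^2w_0,\qquad V_1=\cN^2e^{hT}w_1(\lambda\delta^4)^2 .
$$
Lemma \ref{lem-osc}(c) gives $\|u(0)\|_p\approx\cN V_0^{\frac1p-\frac12}$ for $1\le p\le2$. By \eqref{residual}, it follows that $\|u(\tau_1)\|_2\approx\cN$. Lemma \ref{lem-osc}(d) and \eqref{subst} give $\|u(\tau_1)\|_\infty\le C\cN V_1^{-1/2}$. Consequently $\|u(\tau_1)\|_{p'}\le C\cN V_1^{\frac12-\frac1p}$ for $1<p<2$. By \eqref{approx},
$$
c\,\cN^2\le|\langle F(\sqrt\cL)u(0),u(\tau_1)\rangle|\le C\|F(\sqrt\cL)\|_{L^p\to L^p}\,\cN^2(V_0/V_1)^{\frac1p-\frac12}.
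$$
Finally,
$$
V_1/V_0=\lambda^2\delta^8(w_1/w_0)^{\kappa+4}=\lambda^{2+(1-\theta)(\kappa+4)-(2\kappa+16)\sigma}.
$$
Suppose that \eqref{MH} holds. Letting $\lambda\to\infty$ and recalling that $T\approx\log\lambda$, we obtain
$$
s\ge\Big(\frac1p-\frac12\Big)\big(2+(1-\theta)(\kappa+4)-(2\kappa+16)\sigma\big).
$$
Now let $\sigma\to0$ and $p\to1$.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Magnetic Laplacians on a surface}

Let $M$ be a principal circle bundle over a closed oriented Riemannian surface, and let $\alpha$ be a connection form. With the lifted metric and the invariant volume, $\cL$ is the direct sum of the magnetic Laplacians $H(\beta\A)$, $\beta\in\Z$, and $B$ is the magnetic field up to sign. Suppose that the zero set of $B$ consists of disjoint smooth closed curves, along each of which $B$ vanishes to a constant finite order. Then (H) holds. Over a closed curve the connection form has constant coefficients in a suitable gauge, so the characteristic foliation is linear. Thus $\varsigma(\cL)=3/2$, whatever the orders of vanishing and the fluxes are.

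\subsection{Operators on the three-torus}

On $(\R/2\pi\Z)^3$ with Lebesgue measure, let
$$
\cL=X^*X+Y^*Y,\qquad X=\partial_x,\quad Y=\partial_y+(a(x)+h\sin t)\partial_t,
$$
where $a$ is a nonconstant trigonometric polynomial. Then $B=\pm a'(x)$, and (H) holds. Let $x_c$ be a zero of $a'$ of order $\kappa$. The leaves on the torus $x=x_c$ solve $dt/dy=a(x_c)+h\sin t$.

If $h=0$, the foliation is linear. If $|a(x_c)|>|h|$, it becomes linear in the coordinate $\int(a(x_c)+h\sin t)^{-1}dt$.

If $|a(x_c)|<|h|$, the field $(a(x_c)+h\sin t)\partial_t$ has a repelling simple zero. Linearizing it by a coordinate $z=z(t)$, we obtain a frame of the form \eqref{frame} with $m\equiv1$. For odd $\kappa$, Theorem \ref{thm-low} gives $\varsigma(\cL)\ge1+(\kappa+4)/4$.

Taking $a=\cos x$ proves \eqref{jump} for the family \eqref{family}. Taking $a=(1-\cos x)^n$, for which $Q=2n+3$, we find
\begin{equation}\label{unbounded}
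\varsigma(\cL)=\frac32\quad\text{if }h=0,\qquad\qquad1+\frac Q4\le\varsigma(\cL)\le\frac Q2\quad\text{if }h\ne0 .
\end{equation}

\subsection{First-order vanishing}

\begin{proof}[Proof of Corollary \ref{main-3}]
The first assertion follows from \eqref{unbounded}. For the second, note that (H) with $\kappa_*=1$ is an open condition, and that hyperbolic closed leaves persist under small perturbations. By Theorem \ref{main-2}, it remains to show that forms with such a leaf are dense.

Choose a collar of a component $\Sigma_0$ of $\Sigma$ in which $\partial_x$ is horizontal. There $\alpha$ is a family of one-forms on $\Sigma_0$ depending on $x$, and $\alpha\wedge d\alpha=\alpha\wedge dx\wedge\partial_x\alpha$. At $x=0$ the form $\partial_x\alpha$ is thus a multiple of $\alpha$. After multiplying $\alpha$ by a positive function, we may assume that $\partial_x\alpha=0$ at $x=0$.

Let $\gamma$ be a small one-form on $\Sigma_0$, and let $\zeta(x)$ be a cutoff equal to $1$ near $0$. The field of $\alpha+\zeta(x)\gamma$ still vanishes to first order on $\Sigma_0$, and the new characteristic foliation is the kernel of $\alpha|_{\Sigma_0}+\gamma$. By Peixoto's theorem \cite{Px}, this foliation is Morse--Smale for suitable arbitrarily small $\gamma$. Having no singular points, it then has a hyperbolic closed leaf.
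\end{proof}

\end{document}
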